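\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Work-Efficient Parallel Approximation of\\ $T$-Joins, Metric Matching and Metric TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all fixed $\eps,\delta>0$, we compute a $(1+\eps)$-approximate minimum $T$-join of a weighted graph with polylogarithmic depth and $O(mn^{\delta})$ work. This also gives a $(1+\eps)$-approximate minimum-weight perfect matching in the shortest path metric. Another choice of parameters gives $n^{o(1)}$ depth and $m^{1+o(1)}$ work. Earlier algorithms of polylogarithmic depth either lose a factor of $2$ or compute determinants of dense matrices. Our algorithm is randomized. It rests on the observation that the residual graph of a partial matching, despite its negative edges, can be replaced by a sparse graph with positive weights on a larger scale.

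\smallskip

For metric TSP, we obtain a $(3/2+\eps)$-approximate tour with polylogarithmic depth and $\tO(m)+O(n^{1+\delta})$ work. When the metric is given explicitly, this work is optimal up to polylogarithmic factors.
\end{abstract}

\tableofcontents

\section{Introduction}

Minimum-weight perfect matching and the traveling salesperson problem (TSP) are among the oldest problems of combinatorial optimization. In a metric, they are linked by the algorithm of Christofides and Serdyukov~\cite{Chr76,Ser78}, which finds a $3/2$-approximate tour by matching the odd-degree vertices of a minimum spanning tree. When the metric is given by a graph, this matching step is the \emph{minimum $T$-join problem}. It is the only step that does not follow from standard parallel primitives.

We ask whether this step can be performed to accuracy $1+\eps$ with small depth and with work close to the size of the graph. For a graph with $n$ vertices and $m$ edges, earlier algorithms meet at most two of these three requirements. Kindervater, Lenstra and Shmoys~\cite{KLS89} gave a randomized approximation scheme of polylogarithmic depth in 1989. It relies on exact parallel matching, for which the known algorithms, such as~\cite{MVV87}, compute determinants of $|T|\times|T|$ matrices. Coupette, Montaseri and Lenzen~\cite{CML24} achieve polylogarithmic depth and $\tO(m)$ work,\footnote{The notation $\tO(\cdot)$ suppresses a fixed power of $\log n$.} but their ratio is $2+\eps$. Even sequentially, the best bound we know of for ratio $1+\eps$ on sparse graphs is $\tO(m^{3/2})$~\cite{GT91,CQ18}. Our main result meets all three requirements.

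\begin{theorem}\label{thm:join}
Let $1/\log n\le\eps\le 1/2$ and let $1\le k\le\log n$ be an integer. A randomized PRAM algorithm finds, with high probability, a $(1+\eps)$-approximate minimum $T$-join with $(\log n)^{O(k/\eps)}$ depth and $mn^{1/k}(\log n)^{O(k/\eps)}$ work. In particular, for fixed $\eps>0$ it can be run with either of the following bounds:
\begin{itemize}
\item Polylogarithmic depth and $O(mn^{\delta})$ work, for any fixed $\delta>0$.
\item $2^{O(\sqrt{\log n\log\log n})}$ depth and $m\cdot 2^{O(\sqrt{\log n\log\log n})}$ work.
\end{itemize}
\end{theorem}

For TSP, Chekuri and Quanrud~\cite{CQ17} approximated the Held--Karp lower bound in nearly linear time and asked for faster ways to find a $3/2$-approximate tour. They later obtained ratio $3/2+\eps$ in $\tO(m/\eps^2+n^{3/2}/\eps^3)$ sequential time~\cite{CQ18}. Koh, Weinstein and Yingchareonthawornchai~\cite{KWY24} parallelized the computation of the lower bound. We parallelize the computation of the tour, and bring the exponent of $n$ from $3/2$ arbitrarily close to $1$.

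\begin{theorem}\label{thm:tsp}
For $\eps$ and $k$ as in Theorem~\ref{thm:join}, a randomized PRAM algorithm finds, with high probability, a tour of weight at most $3/2+\eps$ times the Held--Karp bound. It has $(\log n)^{O(k/\eps)}$ depth and $\tO(m/\eps^4)+n^{1+1/k}(\log n)^{O(k/\eps)}$ work.
\end{theorem}

Both theorems are meant for constant or slowly decreasing $\eps$. We do not obtain a polynomial dependence on $1/\eps$, nor $\tO(m)$ work on sparse graphs.

\textbf{$T$-joins and metric matching.} The input is a connected undirected graph $G=(V,E)$ with weights $w(e)>0$, and a set $T\subseteq V$ of \emph{terminals} of even size. For $X\subseteq E$, let $\partial X$ be the set of vertices that have odd degree in $X$. We call $X$ a \emph{$T$-join} if $\partial X=T$, and write
\[
\OPT:=\min\{w(X): X\subseteq E,\ \partial X=T\}.
\]
Figure~\ref{fig:example} shows an instance. The value $\OPT$ is also the minimum weight of a perfect matching of $T$ in the shortest path metric~\cite{EJ73}. To turn a $T$-join $X$ into such a matching, pair up the edges of $X$ at every vertex, leaving one edge over at each terminal. This splits $X$ into trails whose ends match $T$ at cost at most $w(X)$, and list ranking finds these ends. Thus Theorem~\ref{thm:join} also applies to metric matching.

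\begin{figure}[ht]
\centering
\begin{tikzpicture}[x=1.4cm]
\foreach \i in {0,...,7} \node[circle,fill,inner sep=2pt] (v\i) at (\i,0) {};
\foreach \i/\j in {0/1,2/3,4/5,6/7} \draw[very thick,blue] (v\i) -- node[below] {$2$} (v\j);
\foreach \i/\j in {1/2,3/4,5/6} \draw (v\i) -- node[below] {$1$} (v\j);
\draw (v0) to[bend left=18] node[above] {$7$} (v7);
\end{tikzpicture}
\caption{An instance with $T=V$. The optimal join is blue and has weight $8$. Matching the three closest pairs first leaves the two end vertices, which are at distance $7$. Undoing those three pairs completes the join at an additional cost of only $8-3=5$.}
\label{fig:example}
\end{figure}

\textbf{Metric TSP.} A \emph{tour} is a closed walk in $G$ that visits every vertex. Let $E(S,\bar S)$ be the set of edges leaving $S$. Every tour has weight at least the \emph{Held--Karp bound}
\begin{equation}\label{eq:hk}
\HK:=\min\{\langle w,x\rangle : x\in\mathbb{R}^E_{\ge0},\ x(E(S,\bar S))\ge2\text{ for all }\emptyset\ne S\subsetneq V\}.
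\end{equation}

\textbf{Related work.} The case $|T|=2$ is the shortest path problem. For it, Cohen~\cite{Coh00} obtained polylogarithmic depth and $O(mn^\delta)$ work using hopsets, and Theorem~\ref{thm:join} extends this bound to all $T$. For shortest paths and for transshipment, which is the bipartite analogue of our problem, the work was later reduced to $\tO(m)$ by continuous optimization~\cite{Li20,ASZ20}. Those methods do not handle the odd-cut constraints of $T$-joins. The algorithm of~\cite{CML24} parallelizes the $2$-approximation of Goemans and Williamson~\cite{GW95}.

Much more is known about \emph{maximum}-weight matching. It has a linear-time approximation scheme~\cite{DP14}, which Huang and Su~\cite{HS23} parallelized by building on Fischer, Mitrovi\'c and Uitto~\cite{FMU22}. See~\cite{Che26} for recent progress in other models. Applied to our problem, these algorithms make an additive error of $\eps|T|$ times the largest relevant distance, which can far exceed $\OPT$. A recent preprint~\cite{Ope26} reports an almost-linear time algorithm for maximum matching in general graphs. That result is sequential and concerns unweighted graphs.

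Distances in undirected graphs with negative edges but no negative cycles were studied by Seb\H{o}~\cite{Seb90}, and algebraically by Gabow and Sankowski~\cite{GS13}. We credit the other techniques that we borrow where they are used.

\section{Technical Overview}

Suppose that weights are integers and that a terminal may stay unmatched at a penalty $\ell$. This version can be solved to additive error $O(|T|)$ with depth polynomial in $\ell$ and $\log n$. We would like to solve it for a small $\ell$, rescale, and continue with the unmatched terminals. The difficulty is visible in Figure~\ref{fig:example}: a good solution may have to undo an arbitrarily long chain of earlier pairs.

To allow for this, we add an edge of negative weight for every matched pair. Using that edge undoes the pair. The dual variables of the matching show that no path in this residual graph is very negative, however many negative edges it contains.

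\begin{definition}[Stable graph]\label{def:stable}
A graph $\Gamma$ with integer weights $c$ is \emph{$\ell$-stable} if $c(C)\ge|C|$ for every cycle $C$ and $c(P)\ge|P|-2\ell$ for every path $P$. Its \emph{residual distance} is given by $\rho(v,v):=0$ and
\[
\rho(u,v):=40\ell+\min\{c(P): P\text{ is a $u$--$v$ path}\}\qquad(u\ne v).
\]
\end{definition}

Our main observation is that a stable graph behaves like a graph with positive weights once every path pays the fee of $40\ell$. First, $\rho$ is a metric. Second, paths do not compete for negative edges: any family of paths, even if all of them use the same negative edges, can be merged into one edge set whose extra cost is covered by the fees. The remaining task is therefore an ordinary matching problem in the metric $\rho$. All nonzero distances in $\rho$ exceed $\ell$, so we can rescale and repeat.

Two obstacles remain. The first is that we need a sparse graph, an \emph{emulator}, that represents $\rho$. Building it requires shortest paths in $\Gamma$. Bellman--Ford fails here, because a walk can cross a negative edge in both directions. We instead count non-backtracking walks modulo $2$, which makes the offending walks cancel. The second obstacle is that the fees, summed over all scales, could be as large as $\OPT$. We therefore try $O(1/\eps)$ widely spaced penalties at each step, and rescale at one that accounts for little of the cost.

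\textbf{Notation and assumptions.} The input graph is simple and has $n\ge4$ vertices. Intermediate graphs have $n^{O(1)}$ edges and may have parallel edges, but no loops. Paths and cycles repeat no vertex and are identified with their edge sets. Two parallel edges form a cycle. Logarithms are to base $2$. Arithmetic on input weights has unit cost, and a processor can draw a uniform integer from a given range. We use without comment that sorting, prefix sums, list ranking, connected components, minimum spanning forests, Euler tours and the unique $T$-join of a tree can be computed with nearly linear work and polylogarithmic depth~\cite{JaJa92,AV84}.

\subsection{Preliminaries: Joins with Penalties}

Every edge set $X$ is an edge-disjoint union of cycles and of $|\partial X|/2$ paths whose ends pair up $\partial X$. For an instance $I=(G,w,T)$ and a penalty $\lambda\ge0$, define
\[
F_I(\lambda):=\min_{X\subseteq E}\ w(X)+\lambda\,|T\sd\partial X|.
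\]
This function is nondecreasing and at most $\OPT(I)$. A \emph{matching on $T$} is a set $M$ of disjoint pairs of terminals, and $\dist(M)$ is the sum of their distances in $G$.

\begin{proposition}\label{prop:penalty}
$F_I(\lambda)$ is the minimum of $\dist(M)+\lambda(|T|-2|M|)$ over all matchings $M$ on $T$.
\end{proposition}
\begin{proof}
Given $M$, take for $X$ the symmetric difference of shortest paths joining its pairs. Given $X$, decompose it as above, and let $M$ consist of the end pairs of the paths that have both ends in $T$. Then $\dist(M)\le w(X)$. Each unmatched terminal either lies in $T\setminus\partial X$ or is paired with its own vertex of $\partial X\setminus T$. Hence $|T|-2|M|\le|T\sd\partial X|$.
\end{proof}

\subsection{Solving Metric TSP with \texorpdfstring{$T$}{T}-Joins}

Running Theorem~\ref{thm:join} on $G$ itself gives a $(3/2+\eps)$-approximate tour. To reduce the work on dense graphs, we first sparsify a solution of~\eqref{eq:hk}, as Chekuri and Quanrud~\cite{CQ18} do sequentially. We need the following known results.

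\begin{fact}\label{fact:tsp}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{\cite{Wol80,GB93}} A minimum spanning tree has weight at most $\HK$.
\item \textup{\cite{EJ73}} If $x\ge0$ and $x(E(S,\bar S))\ge1$ whenever $|S\cap T|$ is odd, then some $T$-join has weight at most $\langle w,x\rangle$.
\item \textup{\cite{KWY24}} A $(1+\eps)$-approximate solution of~\eqref{eq:hk} can be computed, with high probability, with $\tO(m/\eps^4)$ work and $\tO(1/\eps^4)$ depth.
\item \textup{\cite{Kar99}} Suppose that the edges of a multigraph are sampled independently, each with its own probability, and that every cut has expected size at least $C\eps^{-2}\log n$ for a large constant $C$. Then with high probability every cut has at least $1-\eps$ times its expected size.
\item \textup{\cite{NI92}} If $r$ maximal spanning forests are removed one after another from an $r$-edge-connected multigraph, then their union is $r$-edge-connected.
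\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:tsp}]
Compute a minimum spanning tree, and let $T$ be its set of odd-degree vertices. Compute $x$ by (c) and truncate its entries at $2$, which keeps it feasible. Let $p=\lceil C\eps^{-2}\log n\rceil$. Take $\lfloor px_e\rfloor$ copies of each edge $e$, and one more with probability $px_e-\lfloor px_e\rfloor$. By (d), with high probability the result is $r$-edge-connected for $r=\lceil2(1-\eps)p\rceil$. By Markov's inequality, its weight is at most $(1+\eps)p\langle w,x\rangle$ with probability at least $\eps/2$. So the lightest of $O(\eps^{-1}\log n)$ trials has both properties with high probability.

By (e) we extract an $r$-edge-connected subgraph with at most $rn$ edges. Applying (b) with the value $1/r$ on each edge shows that this subgraph contains a $T$-join of weight at most $(1+O(\eps))\HK/2$. We discard parallel copies and find such a join by Theorem~\ref{thm:join}. By (a), an Euler tour of the tree plus the join has weight at most $(3/2+O(\eps))\HK$. It remains to divide $\eps$ by a constant, which the proof of Theorem~\ref{thm:join} permits.
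\end{proof}

\section{Work-Efficient Parallel \texorpdfstring{$T$}{T}-Joins}

This section proves Theorem~\ref{thm:join}. The proof uses no outside results other than the standard parallel primitives.

\textbf{Roadmap.} Section~\ref{sec:partial} solves the problem with a small penalty and shows that the residual graph is stable. Section~\ref{sec:paths} explains how to merge and how to find paths in a stable graph. Section~\ref{sec:emulator} builds the emulator. Section~\ref{sec:main} combines these parts into one rescaling step and iterates it.

\subsection{Stable Graphs from Partial Matchings}\label{sec:partial}

\begin{lemma}[Partial matching]\label{lem:partial}
Let $I=(G,w,T)$ have positive integer weights, and let $\ell\ge1$ be an integer. With $\tO(m)\,\ell^{O(1)}$ work and $\tO(1)\,\ell^{O(1)}$ depth, one can compute a matching $M$ on $T$ and a $u$--$v$ walk in $G$ for each $uv\in M$. Let $a(uv)$ be the weight of this walk, and let $D$ be the set of unmatched terminals. With high probability the following hold.
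\begin{enumerate}[label=\textup{(\roman*)}]
\item $a(M)+\ell|D|\le F_I(\ell)+3|T|$.
\item Let $G^+$ be obtained from $G$ by adding any edges of integer weight that leave all distances unchanged. Give each edge of $G^+$ the weight $c(e):=w(e)+1$, and add for each $uv\in M$ a new edge of weight $c(uv):=4-a(uv)$. The resulting graph is $\ell$-stable.
\end{enumerate}
\end{lemma}

We use Edmonds' primal-dual method~\cite{Edm65} with relaxed complementary slackness, as in~\cite{GT91,DP14}. Truncated parallel depth-first search comes from~\cite{FMU22}, and giving up on a few free vertices comes from~\cite{CS22,HS23}. We dispose of an unfinished search by moving its free vertex along the search path, in the manner of auction algorithms~\cite{Ber88}. We give a full proof because we need the dual solution and cannot afford to list all pairs of terminals.

\subsubsection{Maximal Matchings of Close Pairs}

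Given integers $y_v\in[-\ell,\ell]$ for $v\in T$, call a pair $uv$ \emph{close} if $\dist(u,v)\le y_u+y_v+1$. The next claim runs the algorithm of Israeli and Itai~\cite{II86} by counting walks, in the spirit of~\cite{LPP15}.

\begin{claim}\label{claim:oracle}
Suppose we are given pairwise disjoint subsets of $T$, called groups, each labeled left or right. Join a left group and a right group if there is a close pair between them. With $\tO(m)\,\ell^{O(1)}$ work and $\tO(1)\,\ell^{O(1)}$ depth, one can find a maximal matching of the groups. Each matched pair of groups comes with a close pair $uv$ and a $u$--$v$ walk of weight at most $y_u+y_v+1$. The failure probability is at most $(n\ell)^{-C}$, for any desired constant $C$.
\end{claim}
\begin{proof}
Form a bipartite multigraph on the groups, with one edge for each walk of weight at most $y_u+y_v+1$ from a left vertex $u$ to a right vertex $v$. These walks have at most $2\ell+1$ edges, so there are $n^{O(\ell)}$ of them. In each round, a fair coin chooses one side to propose. Every non-isolated group on that side proposes along a uniformly random incident edge. Every group that receives a proposal accepts one, and the matched groups are deleted.

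For the analysis, orient each edge toward an end of larger or equal degree. With probability at least $1/2$, at least half of the edges point to the receiving side. Call a receiver \emph{good} if at least a quarter of its edges point to it. The good receivers are then incident to at least a quarter of all edges. An edge that points to a receiver of degree $d$ is proposed with probability at least $1/d$, and different proposers act independently. So a good receiver is matched with probability at least $1-e^{-1/4}$. The expected number of edges thus falls by a constant factor in each round, and $O(\ell\log n)$ rounds suffice.

To implement a round, let $N(x,b)$ count the walks from $x$ to a vertex $v$ of a surviving receiver that have weight at most $b+y_v$. Then $N(x,b)=0$ for $b<-\ell$, and
\[
N(x,b)=[x\text{ lies in a surviving receiver and }b+y_x\ge0]+\sum_{e=xx'}N(x',b-w(e)).
\]
We evaluate this for $b=-\ell,\dots,\ell+1$ in order. The numbers have $O(\ell\log n)$ bits. A proposer chooses one of its vertices $u$ with probability proportional to $N(u,y_u+1)$, and then samples the walk edge by edge from the terms of the recurrence.
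\end{proof}

\subsubsection{The Primal-Dual Algorithm}

We maintain integers $y_v$ for $v\in T$, and a laminar family of odd subsets of $T$ that contains all singletons. Its other members are \emph{blossoms}, and its maximal members are \emph{nodes}. Each blossom $B$ has an even integer $z_B\ge0$. It is partitioned into an odd number of children, which are arranged in a cycle, and a \emph{blossom pair} joins each two consecutive children.

We also maintain \emph{matched pairs}. Each joins two nodes, and each node meets at most one. A node that meets none is \emph{free}. The \emph{base} of a node is its vertex in the matched pair, or a designated vertex if the node is free. To \emph{expand} a blossom that is a node, we remove it from the family. The child that contains the base keeps this base, and the other children are matched to one another by alternate blossom pairs.

The \emph{slack} of a pair of distinct terminals is
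\[
s(uv):=\dist(u,v)-y_u-y_v+\sum_{B\ni u,v}z_B.
\]
A pair between different nodes is close exactly when its slack is at most $1$. We start with $y=0$, no blossoms and no matched pairs, and perform $\ell$ iterations. After $t$ iterations the following will hold.
\begin{enumerate}[label=(I\arabic*)]
\item All slacks are nonnegative, and $|y_v|\le t$ for all $v$.
\item Matched pairs and blossom pairs have slack at most $2$.
\item Every blossom $B$ that is a node has $z_B\ge2$.
\item The sum of $t-y_x$ over the bases $x$ of free nodes is at most $t|T|/\ell$.
\end{enumerate}

\textbf{One search.} Put $S:=14\ell^2$. A search grows disjoint alternating trees of nodes, one from every free node. Roots are \emph{outer}. The children of an outer node are \emph{inner} and are attached by close pairs. The only child of an inner node is the node matched to it, which is outer.

Each tree starts out \emph{active}, with its root as its \emph{head}. It may later become \emph{paired} or \emph{finished}, and a finished tree may still become paired. A paired tree is left unchanged for the rest of the search. There are three operations.
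\begin{itemize}
\item \textsc{Pair}. Call two unpaired trees adjacent if a close pair joins their outer nodes. Find a maximal matching of these trees and declare the matched trees paired. This takes one call to Claim~\ref{claim:oracle} for each bit of the tree identifiers, with the sides determined by that bit.
\item \textsc{Shrink}. In each active tree, look for a close pair between the head and another outer node of that tree. Such a pair closes an odd cycle of nodes. Turn this cycle into a blossom with $z=0$, whose base is that of the cycle's highest node. The blossom is outer and becomes the head. We run \textsc{Shrink} only directly after \textsc{Pair}, when no close pair joins outer nodes of different unpaired trees. Hence one call to Claim~\ref{claim:oracle} serves all trees: each tree contributes its head as a left group and the union of its other outer nodes as a right group.
\item \textsc{Advance}. Apply Claim~\ref{claim:oracle} with the heads of the active trees as left groups. Each right group is the union of two nodes that are matched to each other and lie in no tree. A head that obtains a right group attaches these two nodes to its tree, and the new outer node becomes the head. Every other head \emph{retreats}: its grandparent becomes the head or, if it is the root, the tree is finished.
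\end{itemize}
To \emph{settle} is to repeat \textsc{Pair} followed by \textsc{Shrink} until \textsc{Shrink} changes nothing. A search settles once, and then $S$ times advances and settles. An outer node of an unpaired tree is \emph{closed} if it is not on the path from the root to the head. In a finished tree all outer nodes are closed.

\begin{claim}\label{claim:search}
A search makes $\tO(S^2)$ calls to Claim~\ref{claim:oracle}. At its end:
\begin{enumerate}[label=\textup{(\alph*)}]
\item Each tree is made up of at most $2S+1$ of the initial nodes, and at most $|T|/S$ trees are active.
\item No close pair joins two different outer nodes of unpaired trees.
\item No close pair joins a closed node to a node outside the trees.
\end{enumerate}
\end{claim}
\begin{proof}
A tree grows at most $S$ times, and each shrinking absorbs an inner node. While settling, a tree that fails to shrink once does not shrink again. So settling takes at most $S+1$ repetitions.

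Consider the number of outer nodes on the path from the root to the head. It starts at one, rises by one when the tree grows, falls by one at a retreat, and does not rise under shrinking. A tree that is still active has therefore grown at least $S/2$ times, so it contains at least $S$ terminals. This proves (a).

At all times, a close pair between two outer nodes of the same unpaired tree has an end in the head. Indeed, \textsc{Shrink} puts the old head and all newly outer vertices into the new head. After settling there is no such pair, and \textsc{Advance} creates no outer node except the new head. Together with the maximality of the last \textsc{Pair}, this gives (b).

A closed node left the path to the head by retreating, and has not changed since. By maximality, every right group close to it was added to a tree in that \textsc{Advance}. No terminal ever leaves the trees, which gives (c).
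\end{proof}

\textbf{One iteration.} Run a search. If it forms more than $|T|/S^2$ pairs of trees, exchange matched and unmatched pairs along the path between the two roots of each pair of trees. Then expand all blossoms created in this search, and search again. This restores the initial nodes, changes no slack, and only removes terms from the sum in (I4). These terms are nonnegative, so (I1)--(I4) are preserved. The number of free nodes falls by more than $2|T|/S^2$, so there are at most $S^2$ repetitions.

Once a search forms at most $|T|/S^2$ pairs of trees, finish the iteration as follows.
\begin{enumerate}
\item In each paired tree, expand the blossoms created in this search and delete all matched pairs. Give the resulting free nodes the sign $-1$.
\item In each unpaired tree, give closed nodes the sign $+1$ and inner nodes the sign $-1$. All remaining nodes, inside or outside the trees, get the sign $0$.
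\item In each active tree, exchange matched and unmatched pairs along the path from the root to the head. The head is now free.
\item For each node, add its sign to $y_v$ for all of its vertices $v$. If it is a blossom $B$, add twice its sign to $z_B$. Then expand blossoms that are nodes and have $z=0$, until none remains.
\end{enumerate}

\begin{claim}\label{claim:invariants}
An iteration preserves \textup{(I1)--(I4)}.
\end{claim}
\begin{proof}
Every node of sign $-1$ was a node at the start of the search. By (I3), the values $z_B$ stay nonnegative and even, and step~4 restores (I3). Slacks within a node do not change. The slack of a pair between two nodes falls by the sum of their signs.

If that sum is positive, one node is closed, and the other is either an outer node of an unpaired tree or lies outside the trees. By Claim~\ref{claim:search}(b,c), the slack was at least $2$. This proves (I1).

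New blossom pairs were matched or close, so they have slack at most $2$. After step~3, a matched pair is of one of three kinds. It may lie outside the trees, or join an inner node to a closed node. In both cases its slack is unchanged. Otherwise it was created in step~3. Then it was close and its nodes have signs $0$ and $-1$, so its slack becomes at most $2$. This proves (I2).

The root of a finished tree keeps its base and has sign $+1$, so its term in (I4) is unchanged. All other free nodes come from steps~1 and~3. By Claim~\ref{claim:search}(a), there are at most $2(2S+1)|T|/S^2+|T|/S\le7|T|/S$ of them. Each contributes at most $2\ell$, for a total of $14\ell|T|/S=|T|/\ell$. This proves (I4).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:partial}]
Run $\ell$ iterations, record the blossoms and their values $z_B$, and then expand all blossoms to obtain $M$. In every recorded blossom, all vertices but one are matched inside it. Each blossom has at most $2S+1$ children, and blossoms are nested $O(\ell S)$ deep. So the bookkeeping fits in the stated bounds. Every pair of $M$ was supplied by Claim~\ref{claim:oracle} while it joined different nodes. At that time $y_u+y_v\le\dist(u,v)$ by (I1), so its walk satisfies $a(uv)\le\dist(u,v)+1$.

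For (i), let $M^*$ be any matching on $T$, with unmatched set $D^*$, and put $\zeta:=\sum_Bz_B(|B|-1)/2$. By (I1) and (I2),
\[
\dist(M^*)\ge y(T\setminus D^*)-\zeta,\qquad \dist(M)\le y(T\setminus D)-\zeta+2|M|.
\]
Moreover $y(D^*)\le\ell|D^*|$ by (I1), and $y(D)\ge\ell|D|-|T|$ by (I4). Hence
\[
\dist(M)+\ell|D|\le\dist(M^*)+\ell|D^*|+2|T|.
\]
Now use $a(M)\le\dist(M)+|M|$ and Proposition~\ref{prop:penalty}.

For (ii), put $c^0:=c-1$. We must show that $c^0$ is at least $0$ on cycles and at least $-2\ell$ on paths. This is clear if no edge of $M$ is used. Otherwise, in the case of a path, drop the parts before the first and after the last edge of $M$. These have nonnegative weight. Replace each remaining maximal subpath in $G^+$ by the pair of its ends, and call this pair a \emph{link}. Links and edges of $M$ alternate. By (I1) and (I2),
\begin{align*}
c^0(\text{subpath of a link }uv)&\ge\dist(u,v)\ge y_u+y_v-\textstyle\sum_{B\ni u,v}z_B,\\
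c^0(\text{edge }uv\in M)&\ge2-\dist(u,v)\ge-y_u-y_v+\textstyle\sum_{B\ni u,v}z_B.
\end{align*}
Add these inequalities. The terms $y_v$ cancel, except at the two ends of a path, where they contribute at least $-2\ell$. Let $W$ be the set of ends of the edges of $M$ that are used. At most one vertex of a blossom $B$ is matched outside $B$, so exactly $\lfloor|W\cap B|/2\rfloor$ of these edges lie inside $B$. The links are disjoint pairs in $W$, so at most that many links lie inside $B$. Thus every $z_B$ has a nonnegative coefficient.
\end{proof}

\subsection{Paths in Stable Graphs}\label{sec:paths}

In this subsection and the next, $(\Gamma,c)$ is a connected $\ell$-stable graph with vertex set $V$ and $m$ edges.

\begin{claim}\label{claim:metric}
The residual distance $\rho$ is a metric, and $\rho(u,v)\ge38\ell$ for $u\ne v$.
\end{claim}
\begin{proof}
The lower bound follows from stability. Let $u,v,x$ be distinct, let $P$ be a $u$--$v$ path, and let $Q$ be a $v$--$x$ path. Follow $P$ from $u$ to its first vertex on $Q$, and then follow $Q$ to $x$. This is a path. It omits one subpath of $P$ and one of $Q$, so its weight is at most $c(P)+c(Q)+4\ell$. Hence $\rho(u,x)\le\rho(u,v)+\rho(v,x)$.
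\end{proof}

\subsubsection{Merging Overlapping Paths}

The symmetric difference of $r$ paths can be expensive, because it may cancel many negative edges. We instead build an edge set that omits only $O(r)$ subpaths in total.

\begin{lemma}[Merging]\label{lem:merge}
Given paths $P_1,\dots,P_r$ in $\Gamma$ with at most $h$ edges each, one can compute an edge set $X$ with
\[
\partial X=\partial P_1\sd\cdots\sd\partial P_r\qquad\text{and}\qquad c(X)\le\sum_{i=1}^r\bigl(c(P_i)+40\ell\bigr),
\]
using $\tO(r)\,h^{O(1)}$ work and $\tO(h)$ depth.
\end{lemma}
\begin{proof}
We treat each component of the union of the paths separately, so assume that the union is connected. Take a spanning tree of the bipartite incidence graph between the paths and their vertices. \emph{Mark} the ends of all paths, and all vertices that have degree at least $2$ in this tree. There are at most $r-1$ vertices of the second kind, so at most $3r$ vertices are marked. Unmarked vertices are leaves of the tree. Therefore, however the marked vertices are split into two nonempty classes, some $P_i$ meets both classes.

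We grow a subgraph $U$ in rounds, as in Bor\r{u}vka's algorithm. Initially $U$ consists of the marked vertices and has no edges. Every component of $U$ will contain a marked vertex. While $U$ is disconnected, each component chooses a subpath of some $P_i$ that starts in it, ends in another component, and has no interior vertex in $U$. Such a subpath exists by the previous paragraph.

Each component sends a token along its subpath, one edge per step. A token \emph{claims} each vertex outside $U$ that it is the first to reach, with ties broken arbitrarily. It stops on reaching a vertex that lies in $U$ or is claimed by another token. Call the subpath it has traversed a \emph{track}. At most one token leaves any given vertex in a round. So two tracks can share an edge only by crossing it in opposite directions, and then it is the last edge of both. In that case we remove it from one of them. Finally we add all tracks to $U$.

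Every component is joined to another one, so the number of components at least halves in each round. Hence there are $O(\log r)$ rounds and at most $6r$ tracks. The tracks are edge-disjoint, each vertex is interior to at most one track, and no marked vertex is interior to any. Cut the tracks at all vertices where some track starts or ends. This leaves at most $6r+12r=18r$ \emph{arcs}, whose interior vertices are unmarked and have degree $2$ in $U$.

The set $\partial P_1\sd\cdots\sd\partial P_r$ consists of an even number of marked vertices. Let $X$ be its join in a spanning tree of $U$. Then $X$ is a union of arcs. Let $X_i$ be the union of the arcs of $X$ whose tracks were taken from $P_i$, and let $b_i$ be their number. The set $P_i\setminus X_i$ consists of at most $b_i+1$ paths, so $c(X_i)\le c(P_i)+2\ell(b_i+1)$ by stability. Summing over $i$ gives $c(X)\le\sum_ic(P_i)+38\ell r$.
\end{proof}

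\subsubsection{Finding Shortest Paths}

A walk is \emph{non-backtracking} if it never traverses the same edge twice in a row. We work with formal power series over $\mathbb{F}_2$ in variables $x_e$, one for each edge. The monomial of a walk or of an edge set is the product of its variables, with multiplicity. For $W\subseteq V$, let $Z_W$ be the sum of the monomials of all edge sets $X$ with $\partial X=W$.

The next identity is a characteristic-two counterpart of the Kac--Ward expansion for the planar Ising model~\cite{KW52}, and it holds in every graph. Cancelling non-simple walks in characteristic two is also familiar from~\cite{BHT12}.

\begin{claim}\label{claim:walks}
Fix $s\in V$, and let $f_v$ be the sum of the monomials of all non-backtracking walks from $s$ to $v$. Then $f_v=Z_{\{s\}\sd\{v\}}/Z_\emptyset$.
\end{claim}
\begin{proof}
Let $f_{v,e}$ be the part of $f_v$ that comes from walks with last edge $e$. For every vertex $v$ and every edge $e=uv$,
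\begin{equation}\label{eq:rec}
f_v=[v=s]+\sum_{e'\ni v}f_{v,e'},\qquad f_{v,e}=x_e\,(f_u-f_{u,e}).
\end{equation}
These equations determine all the series, degree by degree.

Put $\phi_v:=Z_{\{s\}\sd\{v\}}$, and let $\phi_{v,e}$ be the sum of its terms that contain $x_e$. An edge set counted by $\phi_v$ has odd degree at $v$ if $v\ne s$, and even degree at $v$ if $v=s$. Hence $\phi_v=[v=s]Z_\emptyset+\sum_{e'\ni v}\phi_{v,e'}$. Removing $e=uv$ is a bijection from the sets counted by $\phi_v$ that contain $e$ to the sets counted by $\phi_u$ that do not. Hence $\phi_{v,e}=x_e(\phi_u-\phi_{u,e})$. Since $Z_\emptyset$ has constant term $1$, it is invertible, and $\phi/Z_\emptyset$ satisfies~\eqref{eq:rec}.
\end{proof}

\begin{lemma}[Shortest paths]\label{lem:sp}
Let $A\subseteq V$ and let $R\ge40\ell$ be an integer. With $\tO(m)R^{O(1)}$ work and $\tO(1)R^{O(1)}$ depth, one can compute with high probability a minimum-weight path from $A$ to $v$, for every $v\notin A$ with $\rho(v,A)\le R$. These paths have at most $R$ edges.
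\end{lemma}
\begin{proof}
Fix such a vertex $v$, and let $\mathcal P$ be the set of minimum-weight paths from $A$ to $v$. They have weight at most $R-40\ell$. By stability they have at most $R$ edges, each of weight at most $R$. We delete all heavier edges, after which $|c(e)|\le R$ for all $e$.

Let $f_v$ now denote the sum of the series of Claim~\ref{claim:walks} over $s\in A$. Then~\eqref{eq:rec} holds with $[v\in A]$ in place of $[v=s]$, and
\[
f_v=\sum_{s\in A}Z_{\{s,v\}}\sum_{j\ge0}(1+Z_\emptyset)^j.
\]
Each term on the right is the monomial of a path from $A$ to $v$, multiplied by the monomials of zero or more cycles. Cycles have positive weight. So the terms of minimum $c$-weight are exactly the paths in $\mathcal P$. Each occurs once, because a path determines its end $s$.

\emph{Isolating one path.} We use a variant of the isolation lemma~\cite{MVV87} that needs only small weights. Let $p:=1/(10R)$, and draw independent integers $\gamma_e\ge0$ with $\Pr[\gamma_e=j]=p(1-p)^j$. Consider the paths of $\mathcal P$ that maximize $\gamma$. Fix an edge $e$ and all other values $\gamma_{e'}$. There is a threshold $\tau\in\mathbb{Z}\cup\{\pm\infty\}$ such that $e$ lies in every maximizer if $\gamma_e>\tau$, and in none if $\gamma_e<\tau$. For every $\tau$ we have $\Pr[\gamma_e=\tau]\le\frac{p}{1-p}\Pr[\gamma_e>\tau]$. So the maximizer fails to be unique with probability at most
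\[
\frac{p}{1-p}\sum_e\Pr[e\text{ lies in every maximizer}]\le\frac{pR}{1-p}\le\frac19.
\]
With probability at least $9/10$, all $\gamma_e$ are at most a suitable integer $\bar\gamma=O(R\log n)$. Otherwise we abandon the trial. Put $\hat c:=(R\bar\gamma+1)c-\gamma$. Among the monomials of $f_v$ of degree at most $R$, those of minimum $\hat c$-weight are exactly the maximizers.

\emph{Reading off the path.} We use a linear sketch of edge identifiers, as in~\cite{AGM12}. Assign each edge independently to one of $10R^2$ buckets. Let $\sigma(e)$ be the bit vector that holds a nonzero identifier of $e$ in the bucket of $e$ and is zero elsewhere. Extend $\sigma$ to monomials by summing over their variables, with multiplicity, modulo $2$.

For each series in~\eqref{eq:rec}, each degree $j\le R$ and each integer $b$, consider its monomials of degree $j$ and $\hat c$-weight $b$. We store the parity of their number and the sum of their vectors $\sigma$. Both are $\mathbb{F}_2$-linear functions of the series. Multiplication by $x_e$ shifts $j$ and $b$, and adds the parity times $\sigma(e)$ to the stored vector. Only $\tO(R^4)$ values of $b$ occur. So~\eqref{eq:rec} yields all stored values, for all vertices at once, within the stated bounds.

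At $v$, add the stored values over $j\le R$ and take the least $b$ of odd parity. If the maximizer $P$ is unique, the stored vector is $\sum_{e\in P}\sigma(e)$. With probability at least $19/20$, the edges of $P$ lie in distinct buckets, and then this vector lists them. A trial thus succeeds for $v$ with probability more than $1/2$. We run $O(\log n)$ trials, discard outputs that are not paths from $A$ to $v$, and keep the lightest.
\end{proof}

\subsection{A Sparse Emulator for the Residual Distance}\label{sec:emulator}

The \emph{shortcut} of a $u$--$v$ path $P$ in $\Gamma$ is an edge $uv$ of weight $c(P)+40\ell$, stored together with $P$. Its weight is at least $\rho(u,v)$. We approximate $\rho$ by a sparse graph of shortcuts, using the construction of Thorup and Zwick~\cite{TZ06}. The analysis adapts the ones for hopsets in~\cite{HP19,EN19}. Let $1\le k\le2\log n$ and $1/\eta$ be positive integers, and put
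\begin{equation}\label{eq:beta}
\theta:=\frac{\eta}{18k},\qquad\beta:=\frac{480}{\eta}\,\theta^{-k}.
\end{equation}

\begin{lemma}[Emulator]\label{lem:emulator}
With $\tO(mn^{1/k})(\beta\ell)^{O(1)}$ work and $\tO(1)(\beta\ell)^{O(1)}$ depth, one can compute a connected graph $H$ on $V$ that consists of $m+\tO(n^{1+1/k})$ shortcuts of paths with at most $\beta\ell$ edges. With high probability, for all $u,v\in V$,
\[
\dist_H(u,v)\le(1+\eta)^2\rho(u,v)+\beta\ell.
\]
\end{lemma}
\begin{proof}
Put $L:=160\ell/\eta$ and $R_i:=3L\theta^{-i}$, so that $R_k=\beta\ell$. Let $A_0:=V$ and $A_k:=\emptyset$. For $0<i<k$, let $A_i$ contain each vertex of $A_{i-1}$ independently with probability $n^{-1/k}$. Define
\[
B_i(v):=\{x\in A_i\setminus\{v\}:\rho(v,x)<\rho(v,A_{i+1})\}\qquad(0\le i<k).
\]
With high probability all these sets have size at most some $s=\Theta(n^{1/k}\log n)$. For $i<k-1$, this is because one of the $s$ vertices of $A_i\setminus\{v\}$ nearest to $v$ lies in $A_{i+1}$. For $i=k-1$, it is because $|A_{k-1}|\le s$.

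For each $i<k$, draw $O(s\log n)$ subsets of $A_i$, keeping each vertex with probability $1/s$. Apply Lemma~\ref{lem:sp} with $R=R_k$ to each $A_i$ and to each of these subsets. Let $H$ consist of the shortcuts of all single edges of $\Gamma$, and of those shortcuts of the returned paths that have weight at most $R_k$.

For $x\in B_i(v)$, a subset meets $B_i(v)\cup\{v\}$ exactly in $x$ with probability at least $1/(4s)$. In that case $x$ is its unique vertex nearest to $v$. So with high probability:
\begin{enumerate}[label=(E\arabic*)]
\item If $\rho(v,A_i)\le R_k$, then some $p\in A_i$ has $\dist_H(v,p)=\rho(v,p)=\rho(v,A_i)$.
\item If $x\in B_i(v)$ and $\rho(v,x)\le R_k$, then $\dist_H(v,x)=\rho(v,x)$.
\end{enumerate}

\emph{From a path to a chain.} Fix $u\ne v$ and a minimum-weight $u$--$v$ path $P$. Make each edge of weight more than $L$ a piece of its own. Scan each maximal remaining subpath, and end a piece as soon as its weight exceeds $L$ or the subpath ends. If $b$ pieces have weight more than $L$, then there are at most $b+1$ others. By stability $c(P)\ge bL-2\ell(b+1)$, so $b\le2\rho(u,v)/L$.

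Give each piece $Q$ the positive \emph{length} $c(Q)+40\ell$. This is at least the residual distance between its ends. A piece of length more than $R_0$ is a single edge, so its shortcut lies in $H$. A \emph{chain} is a sequence of consecutive pieces. The chain of all pieces has length at most $\rho(u,v)+80\ell b\le(1+\eta)\rho(u,v)$.

\emph{Good chains.} Call a chain with ends $x,x'$ and length $\lambda$ \emph{$i$-good} if
\[
\dist_H(x,x')\le(1+18\theta i)\lambda+9\theta R_i.
\]
For $i\ge1$, split a chain of length $\lambda$ greedily into \emph{blocks}, each of which has length at most $R_{i-1}$ or is a single longer piece. Blocks of the second kind are $(i-1)$-good. Any two consecutive blocks have total length more than $R_{i-1}$, so there are at most $2\lambda/R_{i-1}+1$ blocks. Hence, summed over any set of $(i-1)$-good blocks, the distances in $H$ exceed the lengths by at most
\begin{equation}\label{eq:excess}
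18\theta(i-1)\lambda+9\theta R_{i-1}\Bigl(\frac{2\lambda}{R_{i-1}}+1\Bigr)\le18\theta i\lambda+R_{i-1}.
\end{equation}

We show by induction on $i<k$ that if a chain of length $\lambda\le R_i$ is not $i$-good, then both its ends have residual distance at most $2R_i$ from $A_{i+1}$. By symmetry it suffices to consider its first vertex $x$. For $i=0$, (E2) gives $x'\notin B_0(x)$, so $\rho(x,A_1)\le\rho(x,x')\le R_0$.

Let $i\ge1$. Since $9\theta R_i=9R_{i-1}$, bound~\eqref{eq:excess} shows that some block is not $(i-1)$-good. Consider the chain from the start of the first such block to the end of the last one, and let $\lambda'$ be its length. By induction and (E1), its two ends are within distance $2R_{i-1}$ in $H$ of vertices $p,p'\in A_i$, respectively. Thus $\rho(p,p')\le\lambda'+4R_{i-1}\le R_k$.

Suppose that $p'=p$ or $p'\in B_i(p)$. By (E2), the route through $p$ and $p'$ joins these two ends with weight at most $\lambda'+8R_{i-1}$. Together with~\eqref{eq:excess}, this would make the original chain $i$-good. So $\rho(p,A_{i+1})\le\rho(p,p')$, and therefore $\rho(x,A_{i+1})\le\lambda+6R_{i-1}\le2R_i$. This completes the induction.

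Since $A_k$ is empty, every chain of length at most $R_{k-1}$ is $(k-1)$-good. Apply~\eqref{eq:excess} with $i=k$ to the chain of all pieces. As $18\theta k=\eta$, we get $\dist_H(u,v)\le(1+\eta)^2\rho(u,v)+R_{k-1}$.
\end{proof}

\subsection{Rescaling the Instance, and Proof of Theorem~\ref{thm:join}}\label{sec:main}

Put $q:=\lceil C_1/\eps\rceil$ and $1/\eta:=\lceil C_2\eps^{-1}\log n\rceil$, where $C_1$ and then $C_2$ are sufficiently large constants. With $\beta$ as in~\eqref{eq:beta}, define
\[
\kappa:=\beta^q,\qquad\ell_i:=\kappa\beta^i/\eta\quad(-1\le i\le q).
\]
For $\eps=\Omega(1/\log n)$, we have $\beta=(\log n)^{O(k)}$. We write $K$ for any quantity of the form $(\log n)^{O(k/\eps)}$. In particular, $(\beta\ell_q)^{O(1)}$ has this form.

Call an instance \emph{normalized} if its weights are integers that are at least $1/\eta$. Since a $T$-join has at least $|T|/2$ edges, a normalized instance satisfies
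\begin{equation}\label{eq:few}
|T|\le2\eta\,\OPT(I).
\end{equation}

\subsubsection{One Rescaling Step}

Given a normalized instance $I=(G,w,T)$ with $m$ edges, we proceed as follows.
\begin{enumerate}
\item For $i=0,\dots,q$, apply Lemma~\ref{lem:partial} with penalty $\ell_i$. Let $M_i$ be the matching, $a_i$ the total weight of its walks, and $D_i$ its unmatched set.
\item Choose $i\in\{0,\dots,q-1\}$ to minimize
\[
g_i:=\max(a_{i+1}-a_i,0)+\ell_i|D_i|+\ell_{i+1}|D_{i+1}|.
\]
Write $g,\ell,a,M,D$ for the objects with index $i$, and $a',M',D'$ for those with index $i+1$.
\item Form $G^+$ by adding an edge for each pair of $M'$, with the weight of its walk. Let $(\Gamma,c)$ be the $\ell$-stable graph that Lemma~\ref{lem:partial}(ii) builds from $G^+$ and $M$. We regard $E(G)$, $M$ and $M'$ as disjoint edge sets of $\Gamma$.
\item Compute $H$ from $\Gamma$ by Lemma~\ref{lem:emulator}. The set $M\cup M'$ is a disjoint union of paths and cycles. Cut each of these paths into subpaths of $\ell$ edges, the last one possibly shorter, and add their shortcuts to $H$. Let $w_H$ denote the weights of $H$.
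\item Return $I':=(H,w',D)$, where $w':=\lceil w_H/\kappa\rceil$.
\end{enumerate}
This takes $mn^{1/k}K$ work and $K$ depth, and $H$ has $m+\tO(n^{1+1/k})$ edges. Since $w_H\ge38\ell\ge\kappa/\eta$, the instance $I'$ is normalized, and $w_H\le\kappa w'\le(1+\eta)w_H$.

\begin{lemma}[Rescaling]\label{lem:step}
There is an absolute constant $C\ge1$ such that, with high probability:
\begin{enumerate}[label=\textup{(\alph*)}]
\item From any $Y\subseteq E(H)$ one can compute, within the same bounds, a set $X\subseteq E(G)$ with $T\sd\partial X=D\sd\partial Y$ and $w(X)\le a+\kappa w'(Y)$.
\item $a+\kappa\,\OPT(I')\le(1+C\eta)\OPT(I)+Cg$.
\item $g\le C\bigl(F_I(\ell_q)/q+\eta\,\OPT(I)\bigr)$.
\item $F_I(\ell_0)\le a+g$ and $F_I(\ell_q)\le a+\kappa F_{I'}(\ell_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply Lemma~\ref{lem:merge} to the paths stored with the edges of $Y$. This gives $X_0\subseteq E(\Gamma)$ with $\partial X_0=\partial Y$ and $c(X_0)\le w_H(Y)$. In $X_0\sd M$, replace every edge of $M$ or $M'$ by its walk. Let $X$ be the set of edges of $G$ that now occur an odd number of times. Then $\partial X=\partial Y\sd T\sd D$, and
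\[
w(X)\le a-a(X_0\cap M)+w(X_0\setminus M)\le a+c(X_0)\le a+\kappa w'(Y).
\]

(b) For a vertex set $W$ of even size, let $\mu(W)$ be the minimum weight of a perfect matching of $W$ under $\rho$. Claim~\ref{claim:metric} gives $\mu(W\sd W')\le\mu(W)+\mu(W')$. Decomposing a set $X\subseteq E(\Gamma)$ into paths and cycles, and dropping the cycles, gives $\mu(\partial X)\le c(X)+20\ell|\partial X|$.

Let $J$ be an optimal $T$-join. Then $\partial(J\cup M)=D$, $c(J)\le(1+\eta)\OPT(I)$, and $c(M)\le2|T|-a$. Hence
\begin{equation}\label{eq:mu}
\mu(D)\le(1+\eta)\OPT(I)-a+2|T|+20g.
\end{equation}
Next, $\partial(M\cup M')=D\sd D'$ and $c(M\cup M')\le a'-a+3|T|$. Step~4 cuts the paths of $M\cup M'$ into at most $|D\sd D'|/2+|T|/\ell$ subpaths. Their shortcuts form a $(D\sd D')$-join in $H$ of weight at most
\[
a'-a+20\ell(|D|+|D'|)+43|T|\le\nu:=20g+43|T|.
\]
In particular $\mu(D\sd D')\le\nu$, and so $\mu(D')\le\mu(D)+\nu$.

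By Lemma~\ref{lem:emulator}, $H$ contains a $D'$-join of weight at most $(1+\eta)^2\mu(D')+\beta\ell|D'|/2$. The last term is at most $g$, because $\beta\ell=\ell_{i+1}$. The symmetric difference of the two joins is a $D$-join, so
\[
\kappa\,\OPT(I')\le(1+\eta)\Bigl(\nu+g+(1+\eta)^2\bigl(\mu(D)+\nu\bigr)\Bigr).
\]
Substituting~\eqref{eq:mu} and using $a\ge0$, we obtain $a+\kappa\,\OPT(I')\le(1+\eta)^4\OPT(I)+O(g+|T|)$. Now apply~\eqref{eq:few}.

(c) For $0\le j\le q$, put $\Delta_j:=F_I(\ell_j)-F_I(\ell_{j-1})\ge0$. Proposition~\ref{prop:penalty} and Lemma~\ref{lem:partial}(i) give
\begin{equation}\label{eq:sandwich}
F_I(\lambda)\le a_j+\lambda|D_j|\quad\text{for all }\lambda\ge0,\qquad a_j+\ell_j|D_j|\le F_I(\ell_j)+3|T|.
\end{equation}
Taking $\lambda=\ell_{j-1}\le\ell_j/2$ yields $\ell_j|D_j|\le2\Delta_j+6|T|$. For $j<q$, taking $\lambda=\ell_j$ yields $a_{j+1}-a_j\le\Delta_{j+1}+\ell_j|D_j|+3|T|$. Therefore $g_j\le4\Delta_j+3\Delta_{j+1}+21|T|$. Averaging over $j<q$ gives $g\le7F_I(\ell_q)/q+21|T|$, and~\eqref{eq:few} finishes the proof.

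(d) The first inequality follows from~\eqref{eq:sandwich} and $\ell_0|D|\le g$. The second follows from (a), because $\ell_q=\kappa\ell_0$.
\end{proof}

\subsubsection{Summing the Errors over All Scales}

By part (c), the loss in one step is a small fraction of $F_I(\ell_q)$. By part (d), this quantity is accounted for by the current step and the next one. This is why $q$ need not grow with the number of steps.

\begin{proof}[Proof of Theorem~\ref{thm:join}]
Assume $T\ne\emptyset$. We first normalize the input. Let $\Lambda$ be the weight of the $T$-join contained in a minimum spanning tree. Each edge of this join is a lightest edge across a cut with an odd number of terminals on each side. Every $T$-join crosses that cut, so $\OPT\le\Lambda\le n\,\OPT$. Put
\[
\omega:=\frac{\eta^2\Lambda}{2n^2},\qquad w_0(e):=\Bigl\lceil\frac{\min(w(e),2\Lambda)}{\omega}\Bigr\rceil+\frac1\eta,\qquad I_0:=(G,w_0,T).
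\]
An optimal join is a forest, so $\omega\,\OPT(I_0)\le\OPT+2n\omega/\eta\le(1+\eta)\OPT$. In particular, $\OPT(I_0)\le4n^2/\eta^2$.

Apply the rescaling step repeatedly to obtain $I_1,I_2,\dots,I_N$, stopping when no terminals remain. By Lemma~\ref{lem:step}(b,c) and $F_I\le\OPT(I)$, each step multiplies the optimum by $O(1/\kappa)$, which is at most $1/2$. So $N\le\log(4n^2/\eta^2)+1=O(\log n)$. For large $C_2$ we have $N\eta\le1/q$.

For $j<N$, let $o_j$, $\alpha_j$ and $\xi_j$ be $\kappa^j$ times the values $\OPT(I_j)$, $a$ and $g$ of the step applied to $I_j$. Put $o_N=\alpha_N=\xi_N=0$. Start from the empty join of $I_N$ and apply Lemma~\ref{lem:step}(a) to the steps in reverse order. This gives a $T$-join $J$ with $w_0(J)\le\sum_j\alpha_j$. Define
\[
Q:=\max\Bigl(\sum_j\alpha_j,\ \max_jo_j\Bigr),\qquad\xi:=\sum_j\xi_j.
\]
Part (b) says that $\alpha_j+o_{j+1}\le o_j+C\eta o_j+C\xi_j$. Summing this over $j<t$, for each $t\le N$, gives
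\[
Q\le o_0+CQ/q+C\xi.
\]
Part (d), applied to two consecutive steps, gives $\kappa^jF_{I_j}(\ell_q)\le\alpha_j+\alpha_{j+1}+\xi_{j+1}$. This also holds for $j=N-1$, since $F_{I_N}=0$. Summing part (c) over $j$ therefore gives
\[
\xi\le\frac Cq(2Q+\xi)+CN\eta Q\le\frac Cq(3Q+\xi).
\]
For $q\ge2C$, it follows that $\xi\le6CQ/q$, and so $Q\le o_0+7C^2Q/q$. For large $C_1$, we conclude that $w_0(J)\le Q\le(1+\eps/3)\OPT(I_0)$. Hence
\[
\sum_{e\in J}\min(w(e),2\Lambda)\le\omega\,w_0(J)\le(1+\eps/3)(1+\eta)\OPT\le(1+\eps)\OPT<2\Lambda.
\]
So no edge of $J$ had its weight truncated, and $w(J)\le(1+\eps)\OPT$.

Every $I_j$ has $m+\tO(n^{1+1/k})$ edges. The total depth is thus $K$, and the total work is $(m+n^{1+1/k})n^{1/k}K$. Since $m\ge n-1$, running the algorithm with $2k$ in place of $k$ gives the stated bounds. Every subroutine uses fresh randomness, so a union bound gives success with high probability. The two special cases follow by taking a constant $k>1/\delta$ and $k=\lceil\sqrt{\log n/\log\log n}\,\rceil$, respectively.
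\end{proof}

\end{document}
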